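\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{propA}[thmA]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Compact rank-one ECS manifolds beyond the generic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Derdzinski and Terek showed that a compact rank-one ECS manifold with generic Weyl tensor is covered by one of Roter's model plane waves. We show that genericity can be weakened, but not removed. The conclusion holds whenever the isometries commuting with the Weyl operator have only eigenvalues of modulus one. It fails in every dimension $n\ge9$ and every signature of index at least four, where we find compact translational rank-one ECS manifolds with incomplete null leaves. We also give a locally homogeneous counterexample. All these examples fibre over an incomplete closed integral affine three-manifold, which we construct.
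\end{abstract}
\maketitle

\section*{Introduction and main results}

An \emph{ECS} (essentially conformally symmetric) manifold is a pseudo-Riemannian manifold of dimension $n\ge4$ whose Weyl tensor is parallel and nonzero, while its curvature tensor is not parallel. Olszak \cite{Ol} found on every such manifold a canonical null parallel distribution $\D$, of rank one or two. In the rank-one case $\D$ inherits a flat connection. The manifold is then called \emph{translational} if this connection has finite holonomy, and \emph{dilational} otherwise. The leaves of $\D^\perp$ are totally geodesic and flat. When all of them are complete, the manifold is said to be \emph{$\D^\perp$-complete}.

The basic examples are Roter's \emph{models} \cite{Ro},
\begin{equation}\label{model}
\big(I\times\R\times V,\ \ [f(t)\langle v,v\rangle+\langle Av,v\rangle]\,\dd t^2+\dd t\,\dd s+\langle\dd v,\dd v\rangle\big).\tag{$*$}
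\end{equation}
Here $f$ is a nonconstant function on an open interval $I$, and $A\ne0$ is a traceless self-adjoint endomorphism of a pseudo-Euclidean space $V$. A model has rank one exactly when $\operatorname{rank}A\ge2$, see \cite{DR09,DTc}. The \emph{Weyl operator} $A$ is defined, up to a positive factor, on any rank-one ECS manifold. We write $G_A$ for the group of linear isometries of $V$ commuting with $A$. The manifold is \emph{generic} if $G_A$ is finite.

Derdzinski and Terek \cite[Theorems B, E and Corollary D]{DT} proved that a generic compact rank-one ECS manifold is $\D^\perp$-complete and has a model as its universal covering. They deduced that it is translational, geodesically complete, and not locally homogeneous. In Lorentzian signature, Schliebner \cite{Sch} had identified the universal covering without assuming genericity. The compact examples of \cite{DR10,DTn,DTh}, generic or not, are all quotients of models; see \cite{Te,DTr} for recent accounts. It is therefore natural to ask whether every compact rank-one ECS manifold is covered by a model.

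Our first result extends both structure theorems. We call $A$, and the manifold, \emph{distal} if all eigenvalues of all elements of $G_A$ have modulus one. This includes the generic and Lorentzian cases, and allows $G_A$ to be noncompact. For instance, $A$ is distal whenever no two of its Jordan blocks are identical (Remark \ref{rem:jordan}).

\begin{thmA}\label{A}
Every distal compact rank-one ECS manifold is $\D^\perp$-complete, and its universal covering is isometric to a model. If its Weyl operator is not nilpotent, it is also translational, geodesically complete, and not locally homogeneous.
\end{thmA}

By the \emph{index} of a metric we mean the smaller of the two numbers forming its signature. Combining Theorem \ref{A} with Alexandre's extension \cite{Al} of Carri\`ere's completeness theorem \cite{Ca}, we obtain the following.

\begin{corA}\label{B}
Every compact rank-one ECS manifold of index at most two, and in particular every one of dimension five, is covered by a model.
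\end{corA}

In general, however, the answer to the above question is negative.

\begin{thmA}\label{C}
In every dimension $n\ge9$ and every signature of index at least four there is a compact, real-analytic, translational rank-one ECS manifold in which all leaves of $\D^\perp$ are incomplete. Its universal covering is not isometric to an open subset of any model. It is nevertheless locally isometric to a geodesically complete compact ECS manifold.
\end{thmA}

In fact, all the conclusions quoted from \cite{DT} can fail at once.

\begin{thmA}\label{Dthm}
There is a compact rank-one ECS manifold of dimension $21$ which is dilational and locally homogeneous, and in which all leaves of $\D^\perp$ are incomplete.
\end{thmA}

We do not settle the question in signature $(4,4)$ or in index three, which are the only signatures left. A positive answer in index three would imply completeness of all compact flat manifolds of index two (Remark \ref{rem:three}). For a partial result on that problem, see \cite{DGH1}.

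Theorems \ref{C} and \ref{Dthm} rest on a fact from affine geometry.

\begin{propA}\label{E}
There is a closed connected affine three-manifold $B$ whose holonomy lies in $\GL(3,\Z)\ltimes\Z^3$ and whose developing map is not injective. In particular, $B$ is incomplete.
\end{propA}

Proposition \ref{E} contradicts Markus's conjecture that closed affine manifolds with parallel volume are complete (see \cite{Ca,DGH2}), and we prove it in full. An ingredient of this kind is unavoidable in Theorem \ref{C}, since a compact leaf of $\D^\perp$ in a translational manifold has a parallel volume density.

\section*{How the paper is organized}

\noindent\textbf{Part I.} Sections \ref{s1} and \ref{s2} contain a completeness criterion and the linear algebra of distal operators. Section \ref{s3} collects the facts about ECS manifolds that we use. Theorem \ref{A} and Corollary \ref{B} are proved in Section \ref{s4}.

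\medskip
\noindent\textbf{Part II.} Sections \ref{s5}--\ref{s8}, which are independent of the rest, prove Proposition \ref{E}. We take a branched covering of a three-torus and remove two kinds of regions from it: thin \emph{cores}, which contain the branch curves, and \emph{shells}. The boundaries so created are glued to each other by integral affine maps. The construction depends on an integer $N$, and it yields $N^3$ shells but only $O(N^2)$ cores, so that there are enough shells. In Section \ref{s9} we derive Theorems \ref{C} and \ref{Dthm}.

\section{Completeness of flat connections}\label{s1}

The next lemma is a many-step version of \cite[Lemma 1.2]{DT}. Completeness under a distality hypothesis goes back to Fried \cite{Fr}; for foliations with unipotent structure group, see \cite{HM}.

\begin{lem}\label{lem:complete}
Let a manifold $L$ carry a flat torsion-free connection, a complete Riemannian metric, and parallel distributions $0=\mathcal P_0\subseteq\dots\subseteq\mathcal P_k=TL$. If each $\mathcal P_j/\mathcal P_{j-1}$ is trivialized by parallel sections of bounded quotient norm, then the connection is complete.
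\end{lem}

\begin{proof}
We may assume that $L$ is simply connected. A developing map $D$ then identifies parallel vector fields with vectors, and the $\mathcal P_j$ with fixed subspaces. Suppose that all geodesics tangent to $\mathcal P_{j-1}$ are complete, and let $o\in L$ and $v\in\mathcal P_j$. The component of the field $v$ orthogonal to $\mathcal P_{j-1}$ is bounded, so its integral curve $c$ through $o$ is defined on $\R$. The vector $w(r)=D(o)+rv-D(c(r))$ lies in $\mathcal P_{j-1}$. Hence the curve $r\mapsto\exp_{c(r)}w(r)$ is defined on $\R$. Its image under $D$ is $r\mapsto D(o)+rv$, so it is the geodesic with initial data $(o,v)$. Induction on $j$ completes the proof.
\end{proof}

\section{Distal endomorphisms}\label{s2}

Let $A\ne0$ be a self-adjoint endomorphism of a pseudo-Euclidean space $V$. The isometries $C$ with $CAC^{-1}\in\R A$ form a real algebraic group $G$, in which $G_A$ is normal. Since $G$ has finitely many components, there are two possibilities. Either $CAC^{-1}=\pm A$ for all $C\in G$, or there is a one-parameter subgroup $(C_q)_{q>0}$ of $G$ with $C_qAC_q^{-1}=q^2A$. In both cases,
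\begin{equation}\label{factor}
\parbox{.85\textwidth}{if $q$ ranges over a compact subset of $(0,\infty)$, the isometries $C$ with $CAC^{-1}=q^2A$ lie in $G'G_A$, for some compact set $G'\subseteq G$.}
\end{equation}

\begin{lem}\label{lem:flag}
If $A$ is distal, there are $G$-invariant subspaces $0=V_0\subseteq\dots\subseteq V_k=V$ such that $G_A$ has bounded image in each $\operatorname{End}(V_j/V_{j-1})$.
\end{lem}

\begin{proof}
Let $V_j/V_{j-1}$ be the sum of all irreducible $G_A$-submodules of $V/V_{j-1}$. By normality, $G$ preserves each $V_j$. The image of $G_A$ in $\operatorname{End}(V_j/V_{j-1})$ spans a semisimple algebra, on which the trace form is nondegenerate. Distality bounds the traces of the products $CC'$ for $C,C'\in G_A$. Letting $C'$ run through a basis of this algebra, we see that the image of $G_A$ is bounded.
\end{proof}

\begin{rem}\label{rem:jordan}
Let $\lambda$ be an eigenvalue of $A$, and put $S=A-\lambda$, complexifying if $\lambda\notin\R$. The dimension of
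\[
V_{\lambda,k}=\ker S^k/(\ker S^{k-1}+S\ker S^{k+1})
\]
is the number of Jordan blocks of size $k$ with eigenvalue $\lambda$, and $\langle S^{k-1}\cdot,\cdot\rangle$ induces a nondegenerate form on $V_{\lambda,k}$. Each $C\in G_A$ acts isometrically on these spaces, and every eigenvalue of $C$ occurs on one of them. Thus $A$ is distal if the forms are definite for real $\lambda$, and $\dim V_{\lambda,k}\le1$ for nonreal $\lambda$. This applies to any nonzero nilpotent $A$ on a Lorentzian space. Indeed, $V$ is then the orthogonal sum of one Jordan block of size $2$ or $3$ and a definite subspace of $\ker A$.
\end{rem}

\section{The universal coverings and the models}\label{s3}

Let $M=\widetilde M/\Gamma$ be a compact rank-one ECS manifold, with universal covering $\widetilde M$. After $M$ is replaced by a double covering if necessary, the following holds by \cite[Section 5]{DT}. On $\widetilde M$, the distribution $\D$ is spanned by a parallel field $\mathbf w$, and the leaves of $\D^\perp$ are closed submanifolds. The bundle $\D^\perp/\D$ is trivialized by the pseudo-Euclidean space $V$ of its parallel sections, on which the Weyl tensor induces $A$. There is a smooth positive function $\psi$, constant on the leaves, and each $\gamma\in\Gamma$ determines $q>0$ and an isometry $C$ of $V$, with
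\begin{equation}\label{deck}
\gamma_*\mathbf w=q^{-1}\mathbf w,\quad \gamma_*v=Cv\ \ (v\in V),\quad CAC^{-1}=q^2A,\quad \psi\circ\gamma=q^{-1}\psi.
\end{equation}
The manifold is translational exactly when $q=1$ for all $\gamma$. We also use three known results.
\begin{enumerate}[(a)]
\item If $M$ is $\D^\perp$-complete, then $\widetilde M$ is a model \cite[Theorems A and C]{DT}.
\item If $M$ is translational and $\widetilde M$ is a model, then $M$ is geodesically complete \cite[Remark 6.4]{DT}.
\item If $M$ is translational, it is not locally homogeneous \cite[Section 2]{Te}, and hence the leaves of $\D^\perp$ in $M$ are compact \cite[Theorem A]{DTt}.
\end{enumerate}

In a rank-one model, $\partial_s$ is parallel and spans $\D$. The leaves of $\D^\perp$ are the sets $\{t\}\times\R\times V$ with their standard affine structures \cite[Remark 6.3]{DT}. We will need the classical Rosen form of the metric.

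\begin{lem}\label{lem:rosen}
Let $Y\colon I\to\GL(V)$ satisfy $\ddot Y=(f+A)Y$. The diffeomorphism $(t,s,v)\mapsto(t,\,s-\langle\dot Yv,Yv\rangle,\,Yv)$ pulls the metric \eqref{model} back to
\[
\dd t\,\big(\dd s+\langle\dot Yv,Y\dd v\rangle-\langle Yv,\dot Y\dd v\rangle\big)+\langle Y\dd v,Y\dd v\rangle .
\]
\end{lem}

This follows by substitution: the equation for $Y$ cancels the terms in $\dd t^2$.

\section{Proofs of Theorem \ref{A} and Corollary \ref{B}}\label{s4}

\begin{proof}[Proof of Theorem \ref{A}]
Lift a Riemannian metric from $M$ to $\widetilde M$. Its restriction to a leaf $L$ of $\D^\perp$ is complete, as $L$ is closed. We apply Lemma \ref{lem:complete} to the flag formed by $\D$ and the preimages in $\D^\perp$ of the subbundles spanned by the spaces $V_j$ of Lemma \ref{lem:flag}.

Fix a compact set in $\widetilde M$ meeting all $\Gamma$-orbits. For $x\in L$, choose $\gamma\in\Gamma$ with $\gamma x$ in this set. Since $\psi$ is constant on $L$, the numbers $q=\psi(x)/\psi(\gamma x)$ stay in a compact subset of $(0,\infty)$. By \eqref{deck}, the norm of $\mathbf w$ at $x$ equals that of $q^{-1}\mathbf w$ at $\gamma x$, and so it is bounded on $L$. Similarly, for $v\in V_j$, the quotient norm of $v+V_{j-1}$ at $x$ equals that of $Cv+V_{j-1}$ at $\gamma x$. This is bounded, by \eqref{factor} and Lemma \ref{lem:flag}. Hence $L$ is complete, and (a) shows that $\widetilde M$ is a model.

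If $A$ is not nilpotent, $CAC^{-1}=q^2A$ forces $q=1$. The remaining claims then follow from (b) and (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Now $V$ is definite or Lorentzian. By Theorem \ref{A} and Remark \ref{rem:jordan}, we may assume that $V$ is Lorentzian and $A$ is not nilpotent. Then $M$ is translational, and its leaves are compact by (c). Up to a finite covering, the linear holonomy of a leaf consists of matrices $\left(\begin{smallmatrix}1&*\\0&C\end{smallmatrix}\right)$ with $C\in\mathrm{SO}(V)$.

According to \cite[Theorem 2.3]{Al}, a closed affine manifold is complete if its linear holonomy is block upper triangular, with the first block unipotent upper triangular and the second in a subgroup of the special linear group of discompacity at most one. The group $\mathrm{SO}(V)$ has discompacity one \cite{Ca}. Thus the leaves are complete, and (a) applies.
\end{proof}

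\section{Cores and shells}\label{s5}

A \emph{translation structure} on a topological three-manifold is an $\R^3$-valued atlas whose transition maps are locally translations. We describe it by the closed $\R^3$-valued $1$-form, possibly only piecewise smooth, whose local primitives are the charts. A map between two such manifolds is \emph{integral affine} if, in the charts, it is affine with linear part in $\GL(3,\Z)$.

Let $\T=\R^3/2\Z^3$, with coordinates $x,y,z$ and the distance given by the maximum norm. Let $C_1,C_2,C_3\subseteq\T$ be the images of the coordinate axes, and put
\[
K=C_1\cup C_2\cup C_3,\qquad K'=K+(1,1,1).
\]
Numbers $\delta\in(0,1/8)$ and $b\in(0,\delta/4)$ will be fixed in Section \ref{s6}. We denote by $U$ the closed $\delta$-neighborhood of $K$, and by $U^+$ its open $2\delta$-neighborhood. The \emph{collar} of $\partial U$ is the set where $3\delta/4<\operatorname{dist}(\cdot,K)<5\delta/4$.

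A double covering of $U^+$ is \emph{admissible} if it satisfies two conditions. It is branched along exactly one circle, which is parallel to $C_1$ and at distance less than $3\delta/4$ from it. It is also trivial over some, and hence every, other circle in $U^+$ parallel to $C_1$.

\begin{lem}\label{lem:collar}
Over the collar, any two admissible coverings are isomorphic by a map covering one of the symmetries $(x,y,z)\mapsto(x,\pm y,\pm z)$.
\end{lem}

\begin{proof}
Remove from $U^+$ the closed $3\delta/4$-neighborhood of $C_1$. The remainder contains the collar. Its first homology modulo $2$ has a basis formed by a meridian $\mu$ of $C_1$, a circle parallel to $C_1$, and two loops $l_2,l_3$. These follow $C_2$ and $C_3$, bypassing the removed tube on the side $z>0$ and $y>0$, respectively. Admissibility prescribes the monodromy along the first two classes, and it is nontrivial along $\mu$. The reflection $z\mapsto-z$ adds $\mu$ to $l_2$ and fixes the other three classes. The reflection $y\mapsto-y$ does the same for $l_3$. So the monodromies along $l_2$ and $l_3$ can be matched as well.
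\end{proof}

Let $T=\R^2/2\Z^2$, and fix a double covering $\Theta\to T$ branched over $(0,2b)$ and $(1,1+2b)$. Using $(z,y)$, in this order, as coordinates on $T$, we obtain a branched double covering
\[
\widehat\T=(\R/2\Z)\times\Theta\to\T .
\]
It is admissible over $U^+$ and, after a translation, over $U^++(1,1,1)$. Let $W\subseteq\widehat\T$ be the open set lying over the points at distance greater than $3\delta/4$ from $K\cup K'$.

Suppose that $P$ is a closed three-manifold, with a translation structure on the complement of a closed set $\Xi$.
\begin{itemize}
\item A \emph{core} is a set $\varpi^{-1}(U)$, where $\varpi$ is an admissible covering of $U^+$ by an open subset of $P$, integral affine away from its branch circle.
\item A \emph{shell} is the image, under an integral affine embedding $W\to P\smallsetminus\Xi$, of the part of $W$ over the points at distance at least $\delta$ from $K\cup K'$.
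\end{itemize}

\begin{lem}\label{lem:glue}
Suppose that $P$ contains $2j$ cores and $j$ shells, with $j\ge1$, all pairwise disjoint, and that $\Xi$ is the union of the branch circles of these cores. Then some closed connected affine three-manifold has linear holonomy in $\GL(3,\Z)$ and a noninjective developing map.
\end{lem}

\begin{proof}
Let $S$ be the preimage of $\partial U$ in a fixed admissible covering. It divides the preimage of the collar into an inner and an outer half. Remove the interiors of the cores and shells from $P$. The remainder is a compact manifold disjoint from $\Xi$.

By Lemma \ref{lem:collar}, each of its $4j$ boundary surfaces is identified with $S$ by a map which is integral affine on a two-sided neighborhood. The remainder lies on the outer side of the $2j$ surfaces coming from cores, and on the inner side of the $2j$ surfaces coming from shells. Glue the former to the latter, in pairs. The result is a closed manifold with an affine atlas whose linear parts lie in $\GL(3,\Z)$. Take a component containing one of the glued surfaces.

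The square $\partial U\cap\{x=1\}$ lifts to a closed curve in $\R^3$, while its preimage in $S$ is a single circle covering it twice. Half of this circle is thus a path with distinct endpoints and a closed development. Hence the developing map is not injective.
\end{proof}

\section{Two wedges of closed geodesics}\label{s6}

Take two copies $Z_0$ and $Z_3$ of $(\R/6\Z)\times\R$, with coordinates $(\tau,H)$. Cut both along the rays $\tau\in\{1,2,4,5\}$, $|H|\ge3/2$, and reglue them crosswise. In the resulting surface $Z$, a curve crossing one of the four lines $\tau=1,2,4,5$ stays on its sheet if $|H|<3/2$, and changes sheets if $|H|>3/2$. Writing $Z_k[i,j]$ for the part of $Z_k$ with $i\le\tau\le j$, we divide $Z$ into the eight \emph{strips}
\[
Z_k[-1,1],\quad Z_k[1,2],\quad Z_k[2,4],\quad Z_k[4,5],\qquad k\in\{0,3\}.
\]

Let $c_0$ and $c_3$ be the circles $H=0$ in $Z_0$ and $Z_3$. We define two more simple closed curves:
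\begin{align*}
c_1:&\quad H=-2\tau\ \text{ on }Z_3[-1,1],&&H=\tau-3\ \text{ on }Z_0[1,5],\\
c_2:&\quad H=-\tau\ \text{ on }Z_3[-2,2],&&H=2(\tau-3)\ \text{ on }Z_0[2,4].
\end{align*}
The curves $c_1,c_2,c_3$ meet at $o_3=(0,0)\in Z_3$, and $c_0,c_1,c_2$ meet at $o_0=(3,0)\in Z_0$. There are no other intersections. All four curves cross the four lines at heights $H\in\{0,\pm1,\pm2\}$.

Let $\Pi\subseteq Z$ be the open set of points at vertical distance less than $1/4$ from one of the curves. Then $|H|<9/4$ on $\Pi$, and $|H|<1/4$ on the part of $\Pi$ interior to $Z_3[2,4]$.

We regard the sheet number $k$ as a function on the strips, and define another such function by
\[
\nu=3\ \text{ on }Z_3[2,4]\text{ and }Z_0[-1,1],\qquad \nu=1\ \text{ on }Z_3[1,2],\qquad \nu=-1\ \text{ on }Z_3[4,5],
\]
with $\nu=0$ on the other four strips. With $\eta$ denoting the last coordinate, the form
\begin{equation}\label{theta}
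\theta=\tfrac13\,(\dd\tau,\ k\,\dd\tau+\dd H,\ \nu\,\dd\tau+\dd\eta)
\end{equation}
is a translation structure on $\Pi\times\R$. Its primitives are injective on the product of any coordinate rectangle in $\Pi$ with $\R$.

\begin{lem}\label{lem:wedges}
Some neighborhood of $K$ in $\T$ admits two integral affine embeddings $\iota_0,\iota_3$ into $(\Pi\times\R,\theta)$, with disjoint images, such that $\iota_k(C_1)$ projects homeomorphically onto $c_k$.
\end{lem}

\begin{proof}
Along $c_j$ we have $k\,\dd\tau+\dd H=j\,\dd\tau$. The integrals of $\nu\,\dd\tau$ over $c_0,c_1,c_2,c_3$ are $6,0,0,6$. Hence $c_j$ lifts, through any point above it, to a simple closed geodesic over which $\theta$ has the integral $2v_j$, where
\[
v_0=(1,0,1),\quad v_1=(1,1,0),\quad v_2=(1,2,0),\quad v_3=(1,3,1).
\]
As $\tau$ runs from $0$ to $3$, the coordinate $\eta$ changes by $0$ along a lift of $c_1$, and by $-1$ along a lift of $c_2$. Therefore the lifts of $c_3,c_1,c_2$ through a common point over $o_3$ meet nowhere else. The same is true for the lifts of $c_0,c_1,c_2$ through a common point over $o_0$. A large shift in $\eta$ makes the second wedge of circles disjoint from the first.

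For $k=0,3$, the matrix with columns $v_k,v_1,v_2$ lies in $\GL(3,\Z)$. It is the linear part of a locally affine map, defined near $K$, which sends $K$ bijectively onto the corresponding wedge. A local homeomorphism injective on a compact set is injective near that set.
\end{proof}

We now fix $\delta\in(0,1/8)$ so that $\iota_0$ and $\iota_3$ are defined near the closure of $U^+$. We then fix an integer $\ell>2/\delta$, and set $b=1/(2\ell)$.

For a positive integer $m$, let $L=\ell m^2+1$ and
\[
R=\begin{pmatrix}L&m&\ell m\\ \ell m&1&\ell\\ -m&0&-1\end{pmatrix},\qquad
E=\begin{pmatrix}L&0&0\\ \ell m&0&1\\ -m&1/\ell&0\end{pmatrix}.
\]
Then $\det R=-1$, so that $R\in\GL(3,\Z)$. The columns of $E^{-1}R$ are $e_1$, $(m,\ell m^2,1)/L$ and $(\ell m,-\ell,\ell)/L$, while $E^{-1}e_1=(1,\ell m,-\ell m)/L$. Consequently, as $m\to\infty$,
\begin{equation}\label{limits}
R/L\to\diag(1,0,0),\qquad E^{-1}R\to\diag(1,1,0),\qquad E^{-1}e_1\to0 .
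\end{equation}

\section{A branched covering of the three-torus}\label{s7}

\subsection*{The surface $\Sigma$}
Let $\Sigma'$ be the disjoint union of $N$ copies of $T$ and $N$ copies of $\Theta$. We now call the coordinates of $T$, and their lifts to $\Theta$, $\sigma$ (horizontal) and $h$ (vertical). The set $h\in\Z$ in $\Sigma'$ consists of $N'\le6N$ circles, of total length $12N$. On each circle choose a point over $(0,0)$ or $(1,1)$, and make a vertical slit of half-length $b$ centered there.

On $Z$, put $h=H/(3\ell)$, so that $H=3/2$ corresponds to $h=b$. Keep only the part $|h|\le1/2$, and identify its top with its bottom. The eight strips become cylinders. On each of them replace $\tau$ by a coordinate $\sigma$ running over $[0,4]$, except on $Z_3[2,4]$, where $\sigma$ is to run over $[0,4N'+4]$. In this last cylinder make the slits $|h|\le b$ at $\sigma=4,8,\dots,4N'$, and glue them crosswise to the $N'$ slits of $\Sigma'$.

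We obtain a closed surface $\Sigma$ with a branched covering $(\sigma,h)\colon\Sigma\to\R^2/\Z^2$, which has the following properties.
\begin{enumerate}[(i)]
\item All branch points are simple, and have $\sigma=0$ and $h\in\{-b,b,2b\}$.
\item Over any $\sigma\ne0$, the vertical circles of $\Sigma$ have length $1$, $2$ or $4$.
\item The level $h=0$ consists of two circles. They are made of eight arcs, one for each strip $X$. The arc for $Z_3[2,4]$ includes a detour around each of the $N'$ circles of $\Sigma'$. The $\sigma$-length $l_X$ of each arc is divisible by $4$.
\end{enumerate}
The degree $\Delta=32+4N'+12N$ and the number $\beta=8+2N'+2N$ of branch points are $O(N)$. We fix $N$ so large that
\begin{equation}\label{count}
N^3\ge3\beta\Delta .
\end{equation}
From now on only $m$ varies. It is assumed to be large, and all limits refer to $m\to\infty$.

\subsection*{Stretching the arcs}
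For a strip $X$ of $\tau$-length $|X|$, let $w_X=\frac13|X|\,R(1,k,\nu)$. Fix a smooth function $\varphi\ge0$ on $\R$, supported in $(1/4,3/4)$, with integral $1$. Define $a\colon\Sigma\to\R^3$ by
\[
a=e_1+\varphi(\sigma)(w_X-l_Xe_1)\ \text{ on the cylinder }X,\qquad a=e_1\ \text{ on }\Sigma'.
\]
Locally, $a$ is a smooth function of $\sigma$. It equals $e_1$ wherever $\sigma$ is within $1/4$ of an integer. The integral of $a\,\dd\sigma$ over the arc of $X$ is $w_X$. By \eqref{limits}, the first component satisfies $a_1\ge1$, and $a/|a|\to e_1$ uniformly.

On the arc of $X$ we reintroduce the coordinate $\tau$, as the affine function of $\int a_1\,\dd\sigma$ which has the original values at the two endpoints. We extend it to be constant in the vertical direction. The coordinates $\tau$ and $H=3\ell h$ then identify $\Pi$ with an open subset of $\Sigma$, and $c_0\cup c_3$ with the level $h=0$. Here we use the fact that $|h|<b$ on the part of $\Pi$ in $Z_3[2,4]$, so that this part follows the arc through the slits.

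Let $\tau_0$ be the initial value of $\tau$ on the arc. Let $\Phi$ be the primitive of $\varphi\,\dd\sigma$ along the arc, so that $\Phi$ rises from $0$ to $1$ while $1/4<\sigma<3/4$, and then stays equal to $1$. By \eqref{limits}, uniformly on the arc,
\begin{equation}\label{arc}
\tau-\tau_0\to|X|\,\Phi,\qquad E^{-1}\!\int a\,\dd\sigma\to\tfrac13|X|\,\Phi\,(1,k,0),
\end{equation}
the integral being taken from the initial point.

For a branch point of height $h_0$, let $Q$ be the component containing it of the preimage of the rectangle $|\sigma|<2b$, $|h-h_0|<b/12$. The $\beta$ sets $Q$ are pairwise disjoint, and each is a branched double covering of its rectangle. Moreover,
\begin{equation}\label{disjoint}
Q\cap\Pi=\varnothing .
\end{equation}
Indeed, on $Q$ the number $|H|$ is within $1/8$ of $3/2$ or $3$. At a point of $\Pi$ with $|\sigma|<2b$, formula \eqref{arc} shows that $\tau$ is within $o(1)$ of $\{1,2,4,5\}$. Thus $|H|$ is there within $1/4+o(1)$ of $\{0,1,2\}$.

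\subsection*{The three-manifold $P$}
Let $P$ be the set of all $(p_1,p_2,p_3)\in\Sigma^3$ such that, in $\R/\Z$,
\[
\sigma(p_1)=h(p_2),\qquad \sigma(p_2)=h(p_3),\qquad \sigma(p_3)=h(p_1).
\]
Denote these three common values by $x,y,z$. If $p_i$ is a branch point, then $h(p_{i+1})=0$, with indices modulo $3$, and so $p_{i+1}$ is not one. Thus at most one $p_i$ is a branch point. Near a point where, say, $p_3$ is a branch point, $P$ is parametrized by $(x,p_3)$. It follows that $P$ is a closed three-manifold, and that $(x,y,z)$ is a local homeomorphism away from the set $\Xi$ where some $p_i$ is a branch point.

Let $J\in\GL(3,\Z)$ be the cyclic permutation $e_1\mapsto e_2\mapsto e_3\mapsto e_1$. Since $a/|a|\to e_1$, the closed form
\[
\omega=a(p_1)\,\dd x+Ja(p_2)\,\dd y+J^2a(p_3)\,\dd z
\]
is a translation structure on $P\smallsetminus\Xi$. The cyclic shift $(p_1,p_2,p_3)\mapsto(p_3,p_1,p_2)$ pulls $\omega$ back to $J\omega$, and so it is integral affine.

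\section{Proof of Proposition \ref{E}}\label{s8}

We verify the hypotheses of Lemma \ref{lem:glue}, after changing $\omega$ near $\Xi$.

\medskip
\noindent\emph{Step 1: the shells.}
Choose in $\Sigma'$ a copy of $T$ for $p_1$, a copy of $T$ for $p_2$, and a copy of $\Theta$ for $p_3$. Send $(x,\vartheta)\in\widehat\T$, with $\vartheta$ lying over $(z,y)\in T$, to
\[
(p_1,p_2,p_3)=\big((x,z),\,(y,x),\,\vartheta\big).
\]
One of the $p_i$ can lie on a slit only if $(x,y,z)$ is within $b$ of $K\cup K'$. So this formula defines an embedding $W\to P\smallsetminus\Xi$. It pulls $\omega$ back to $(\dd x,\dd y,\dd z)$. The different choices give $N^3$ disjoint shells.

\medskip
\noindent\emph{Step 2: neighborhoods of the branch curves.}
For each $Q$, let
\[
\mathcal N_Q=\{p\in P:\ p_1\in\Pi,\ p_3\in Q\}.
\]
These sets and their cyclic shifts form $3\beta$ open sets, pairwise disjoint by \eqref{disjoint}. They cover $\Xi$, because $\Pi$ contains the level $h=0$. They miss the images of $W$ in Step 1. Indeed, any point of $Q$ in $\Sigma'$ lies over a point within $3b$ of $(0,0)$ or $(1,1)$, and $3b<3\delta/4$.

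Let $\mathcal Y=\Pi\times(-b/12,b/12)$, and define $\pi\colon\mathcal N_Q\to\mathcal Y$ by $\pi(p)=(p_1,y-h_0)$. We write $y$ also for the last coordinate of $\mathcal Y$. Note that $|h|<3b/2$ on $\Pi$. Given $\pi(p)$, the possible values of $p_3$ therefore form the pullback of the double covering $Q$. This pullback is branched along $(c_0\cup c_3)\times\{0\}$, and it is trivial over the set $H>0$.

The possible values of $p_2$ form an unbranched covering of $\mathcal Y$ of degree $\Delta$. This covering is trivial by (ii), since, by (iii), the function $x=\sigma(p_1)$ on $\Pi$ lifts to $\R/4\Z$. Hence $\mathcal N_Q$ consists of $\Delta$ copies of the above double covering of $\mathcal Y$.

On $\mathcal N_Q$ we have $a(p_2)=a(p_3)=e_1$. Thus $\omega=\pi^*\omega'$, where
\[
\omega'=a\,\dd\sigma+e_2\,\dd y+e_3\,\dd h .
\]

\medskip
\noindent\emph{Step 3: flattening the wedges.}
Fix a relatively compact open set $\mathcal O\subseteq\Pi\times\R$ containing $\iota_0(U^+)$ and $\iota_3(U^+)$. We claim that
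\begin{equation}\label{Psi}
\parbox{.85\textwidth}{there are affine embeddings $\Psi\colon(\mathcal O,\theta)\to(\mathcal Y,\omega')$, with linear part $R$, which converge uniformly to the map $(p,\eta)\mapsto(p,0)$.}
\end{equation}

The forms $\frac13R(1,k,\nu)\,\dd\tau$ and $a\,\dd\sigma$ have the same integral $w_X$ across each strip. Therefore
\[
E^{-1}\big(\tfrac13R(1,k,\nu)\,\dd\tau-a\,\dd\sigma\big)=\dd u
\]
for a function $u\colon\Pi\to\R^3$ which, on each strip, depends only on $\tau$ and vanishes at both ends. By \eqref{limits} and \eqref{arc}, $u\to0$ uniformly. Hence
\[
\epsilon(p,\eta)=u(p)+\tfrac13\big(E^{-1}R-\diag(1,1,0)\big)(0,H,\eta)
\]
tends to $0$ uniformly on $\mathcal O$.

We have $E^{-1}\omega'=E^{-1}a\,\dd\sigma+(0,\dd H/3,\dd y)$. Let $F$ be a primitive of this form on a coordinate box. By \eqref{theta},
\begin{equation}\label{prim}
(p,\eta)\mapsto F(p,0)+\epsilon(p,\eta)\quad\text{is a primitive of }E^{-1}R\,\theta .
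\end{equation}
The map $F$ is the sum of $(0,H/3,y)$ and a function of $\tau$ whose first component is strictly increasing. So $F$ is injective on the whole box. By \eqref{arc}, up to additive constants it converges uniformly to the chart $\big(\tau/3,\,(\int k\,\dd\tau+H)/3,\,y\big)$.

Using finitely many fixed boxes, we may thus define $\Psi(p,\eta)$ as the unique point near $(p,0)$ with
\[
F(\Psi(p,\eta))=F(p,0)+\epsilon(p,\eta).
\]
This does not depend on the choice of $F$, and $\Psi(p,\eta)\to(p,0)$ uniformly. By \eqref{prim}, $\Psi$ is affine with linear part $R$.

If $\Psi(p,\eta)=\Psi(p',\eta')$, then $p$ and $p'$ are close, and so they lie in one coordinate rectangle. By \eqref{prim}, a primitive of $\theta$ on the product of this rectangle with $\R$ takes the same value at $(p,\eta)$ and $(p',\eta')$. The two points therefore coincide, which proves \eqref{Psi}.

\medskip
\noindent\emph{Step 4: the cores.}
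For $k=0,3$, the closed geodesic $\Psi\iota_k(C_1)$ has the direction $Rv_k$, whose first component is positive. The first component of $\omega'$ is a positive multiple of $\dd\tau$. So $\tau$ increases strictly along this geodesic. By \eqref{Psi}, it is the graph over $c_k$ of a continuous function $\zeta_k(\tau)$ with values in the $(H,y)$-plane, and $\zeta_k\to0$ uniformly.

Fix a smooth function $\chi$ on this plane, supported in a small disc about $0$, with $\chi(0)=1$. Near each circle $c_k\times\{0\}$ put
\[
\Lambda(\tau,\zeta)=\big(\tau,\ \zeta+\chi(\zeta)\,\zeta_k(\tau)\big),
\]
and let $\Lambda$ be the identity elsewhere. Then $\Lambda$ is a compactly supported homeomorphism of $\mathcal Y$. It converges to the identity and maps $c_k\times\{0\}$ onto $\Psi\iota_k(C_1)$.

On each component of $\mathcal N_Q$, away from $\Xi$, replace the pullback of $\omega'$ under $\pi$ by its pullback under $\Lambda\pi$. Do the same on the cyclic shifts. Since $\Lambda$ has compact support, this gives a new translation structure on $P\smallsetminus\Xi$, and the shells are unaffected.

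Each component is now, via $\Lambda\pi$, a double covering of $\mathcal Y$ branched along the two geodesics $\Psi\iota_k(C_1)$. The covering which it induces on $U^+$ via $\Psi\iota_k$ is admissible. To see this, shift $\iota_k(C_1)$ by a small fixed positive amount in $H$. The result is the $\iota_k$-image of a circle parallel to $C_1$. Its image under $\Lambda^{-1}\Psi$ lies in the set $H>0$, over which $\pi$ is trivial.

Thus each component contains two disjoint cores, namely the preimages of $\Psi\iota_0(U)$ and $\Psi\iota_3(U)$. In total we have $6\beta\Delta$ cores, and their branch circles make up $\Xi$. By \eqref{count}, we can select $3\beta\Delta$ shells. Lemma \ref{lem:glue} gives a closed affine manifold $B$ with a noninjective developing map $D$, where
\[
D\circ\gamma=R_\gamma D+z_\gamma,\qquad R_\gamma\in\GL(3,\Z),\quad z_\gamma\in\R^3,\qquad\text{for }\gamma\in\pi_1B .
\]

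\medskip
\noindent\emph{Step 5: integral translation parts.}
We use the standard Ehresmann--Thurston deformation. The cocycles $\gamma\mapsto z'_\gamma$ for the representation $\gamma\mapsto R_\gamma$ form a finite-dimensional space defined over $\mathbb Q$. By a partition of unity, each is realized by a smooth map $F\colon\widetilde B\to\R^3$ with $F\circ\gamma=R_\gamma F+z'_\gamma$. Choose such maps $F_i$ for a basis.

For small $\varepsilon_i$, the map $D+\sum\varepsilon_iF_i$ is a local diffeomorphism, as $B$ is compact. It is still noninjective, since the images of two fixed disjoint balls continue to overlap. We choose the $\varepsilon_i$ so that its cocycle is rational, and multiply the map by a common denominator of the values on a finite generating set. \qed

\section{Proofs of Theorems \ref{C} and \ref{Dthm}}\label{s9}

Let $B$ be as in Proposition \ref{E}, with $D$, $R_\gamma$ and $z_\gamma\in\Z^3$ as above. As in \cite{DR10,DTn,DTh}, we use a solution $Y$ in Lemma \ref{lem:rosen} which is compatible with a lattice. The difference is that three of the coordinates on $V$ are replaced by $D$.

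\begin{proof}[Proof of Theorem \ref{C}]
Let $\rho(t)=2+\cos2\pi t$ and
\[
y_\pm=\sqrt\rho\,\exp\Big(\pm\int_0^t\frac{\dd t}{4\rho}\Big).
\]
Then $y_+y_-=\rho$ and $\dot y_+y_--y_+\dot y_-=1/2$. Hence $y_+$ and $y_-$ solve one equation $\ddot y=\phi y$, where $\phi$ is analytic and of period $1$. Also, $y_\pm(t+1)=e^{\pm c}y_\pm(t)$ for some $c>0$. The function $\phi$ is nonconstant, since otherwise $y_\pm$ would be multiples of $e^{\pm ct}$, and $\rho$ would be constant.

Let $y_0>0$ be the first eigenfunction of $-\dd^2/\dd t^2+\phi$ on $\R/\Z$, so that $\ddot y_0=(\phi-\mu)y_0$ for a constant $\mu$. Here $\mu\ne0$, because no nonzero combination of $y_+$ and $y_-$ is periodic.

Put $k=n-8\ge1$. On the space $V=\R^3\times\R^3\times\R^k$ of triples $v=(x,\xi,r)$, let $\langle v,v\rangle=2\,x\cdot\xi+\sum\varepsilon_jr_j^2$, with arbitrary signs $\varepsilon_j$. Set
\[
Y=\diag(y_+,y_-,y_0),\qquad A=\frac{\mu}{k+6}\diag(k,k,-6),\qquad f=\phi-\frac{k\mu}{k+6}.
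\]
Then $A$ is self-adjoint, traceless and invertible, and $\ddot Y=(f+A)Y$. Apply Lemma \ref{lem:rosen}, and rename $s+x\cdot\xi/2$ as $s$. The rank-one model with these data and $I=\R$ takes the form
\begin{equation}\label{metricC}
\dd t\,(\dd s-\xi\cdot\dd x)+2\rho\,\dd x\cdot\dd\xi+y_0^2\sum\varepsilon_j\,\dd r_j^2 .
\end{equation}
Pull this metric back to $\widetilde M=\R\times\R\times\widetilde B\times\R^3\times\R^k$ by substituting $x=D$.

The metric is invariant under integer translations of $t,s,r$, and under the maps $(s,\xi)\mapsto(s+j\cdot x,\ \xi+j)$ with $j\in\Z^3$. These generate an Abelian group, which acts as a lattice of translations on each fibre of $\widetilde M\to\widetilde B$. The metric is also invariant under $\pi_1B$, acting by deck transformations on $\widetilde B$ and by $\xi\mapsto(R_\gamma^{\top})^{-1}\xi$. Since $R_\gamma\in\GL(3,\Z)$ and $j\cdot z_\gamma\in\Z$, this action normalizes the Abelian group.

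The quotient $M$ by both groups is a torus bundle over $B$. It is a compact real-analytic rank-one ECS manifold, and it is translational because $\partial_s$ descends to it. The signs $\varepsilon_j$ realize all the required signatures.

On a leaf of $\D^\perp$ in $\widetilde M$, the $\R^3$-valued function $y_+(t)x$ is a part of $Yv$, and so it is affine. The projection of the leaf onto $\widetilde B$ is therefore an affine submersion. As $\widetilde B$ is incomplete, so is the leaf. Moreover, the developing map of the leaf factors through $(s,D,\xi,r)$, so it is not injective. An isometry of $\widetilde M$ onto an open subset of a model would restrict to an injective developing map of the leaf. Hence no such isometry exists.

Finally, the same construction with $\R^3/\Z^3$ in place of $B$ gives a compact translational quotient of the model \eqref{metricC}. It is locally isometric to $M$, and complete by (b) in Section \ref{s3}.
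\end{proof}

\begin{proof}[Proof of Theorem \ref{Dthm}]
Let $V=\R^{19}$ have the coordinates $x_i,\xi_i\in\R^3$, for $i=1,2,3$, and $r\in\R$. Define the inner product and the self-adjoint operator $A$ by
\[
\langle v,v\rangle=r^2+2\sum x_i\cdot\xi_i,\qquad\langle Av,v\rangle=2\,x_1\cdot\xi_3 .
\]
Then $A^2=0$ and $\operatorname{rank}A=6$. Let $I=(0,\infty)$ and $f=2/t^2$. Put $Y=t^2$ on the $(x_2,\xi_2)$-subspace, and $Y=t^{-1}-tA/2$ on its orthogonal complement. Then $\ddot Y=(f+A)Y$, while $Y$ and $\dot Y$ are self-adjoint and commute. By Lemma \ref{lem:rosen}, the model metric becomes
\[
\dd t\,\dd s+t^{-2}\big(\dd r^2+2\,\dd x_1\cdot\dd\xi_1+2\,\dd x_3\cdot\dd\xi_3\big)+2t^4\,\dd x_2\cdot\dd\xi_2-2\,\dd x_1\cdot\dd\xi_3 .
\]
It is invariant under translations of all coordinates other than $t$. For every $\lambda>0$, it is also invariant under the dilation which fixes $x_1,\xi_3$ and sends
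\[
(t;\ r,s;\ \xi_1,\xi_2;\ x_3,x_2)\ \text{ to }\ (\lambda t;\ \lambda r,\lambda^{-1}s;\ \lambda^2\xi_1,\lambda^{-2}\xi_2;\ \lambda^2x_3,\lambda^{-2}x_2).
\]
Hence it is homogeneous.

Now take $\lambda=(3+\sqrt5)/2$. The matrix $\diag(\lambda,\lambda^{-1})$ is conjugate to an element of $\mathrm{SL}(2,\Z)$, so it preserves a lattice $\mathcal L\subseteq\R^2$. Substitute $x_1=D$. Take $(r,s)$ modulo $\mathcal L$, the pairs $(\xi_1,\xi_2)$ and $(x_3,x_2)$ modulo $\mathcal L\otimes\Z^3$, and $\xi_3$ modulo $\Z^3$. This gives a metric on the product of $(0,\infty)\times\widetilde B$ with a $17$-torus.

The dilation acts isometrically on this product. So does $\pi_1B$, by deck transformations on $\widetilde B$, by $R_\gamma$ on $x_2,x_3$, and by $(R_\gamma^\top)^{-1}$ on the $\xi_i$. The two actions commute, and the quotient is a torus bundle over $S^1\times B$. It is a compact locally homogeneous rank-one ECS manifold of dimension $21$. It is dilational, since the dilation multiplies $\partial_s$ by $\lambda^{-1}$.

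The $x_1$-component of $Yv$ is $t^{-1}x_1$. So every leaf of $\D^\perp$ submerses affinely onto $B$, and is incomplete.
\end{proof}

\begin{rem}\label{rem:three}
In the proof of Theorem \ref{C}, multiply $\rho$ by a constant so that $e^c=\lambda=(3+\sqrt5)/2$. For a compact flat pseudo-Riemannian manifold $(F,g_F)$, Lemma \ref{lem:rosen} shows that
\[
\dd t\,\dd s+y_-^2\,\dd r_1^2+y_+^2\,\dd r_2^2+y_0^2\,g_F
\]
is a rank-one ECS metric on $\R\times(\R/\Z)\times(\R^2/\mathcal L)\times F$. It descends to the compact quotient under $(t,r_1,r_2)\mapsto(t+1,\lambda r_1,\lambda^{-1}r_2)$, whose leaves submerse affinely onto $F$. If $F$ has index two, the overall sign of $g_F$ can be chosen so that the quotient has index three. An extension of Corollary \ref{B} to index three would therefore imply that every such $F$ is complete.

Taking instead a negative definite torus for $F$, we obtain manifolds covered by Theorem \ref{A} which are neither generic nor Lorentzian.
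\end{rem}

\end{document}
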